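\documentclass[prb]{revtex4-1}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rigorous bounds on the chaotic phase space fraction of the double pendulum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of the planar double pendulum show that chaotic trajectories are rare at low and at high energies, and suggest that their share of phase space initially grows exponentially with the energy $E$. We bound this share rigorously at both ends. For equal masses and lengths, invariant tori fill every low energy surface except for a fraction at most $\exp[-\exp(cE^{-1/2}\log(1/E))]$. A doubly exponential bound also holds for almost all masses and lengths. At high energy the fraction is at most $E^{-1+o(1)}$, except on one curve of mass and length ratios, where we obtain $E^{-2/3+o(1)}$. The proofs count the tori inside the resonant islands and need no genericity assumption on the resonances.
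\end{abstract}

\maketitle

\section{Introduction}

\noindent
A Hamiltonian system with two degrees of freedom usually has both regular and chaotic trajectories at a given energy. The simplest global description of this mixture is the fraction of the energy surface on which the motion is chaotic. This quantity is easy to sample numerically. It is much harder to estimate analytically, because the gaps between the KAM tori contain islands with further tori, and these must be counted too.

The double pendulum is a natural system in which to study it, since it approaches an integrable system at both ends of the energy range. Cabrera, Leonel and Marti \cite{CLM} computed the chaotic fraction of a Poincaré section for equal masses and lengths, using the maximum Lyapunov exponent. They found that it rises from nearly zero to nearly one and then falls, and they fitted its initial growth with an exponential in the energy $E$. Jiménez López and García-Garrido \cite{JG} extended the computations to other masses and lengths and tested exponential laws for both the growth and the decay. Related computations exist for the elastic pendulum \cite{Tarigo} and for other systems with two degrees of freedom \cite{TC}. All these results are numerical.

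On the rigorous side, the closest result at low energy is the general theorem of Delshams and Gutiérrez \cite{DG}. Near a nondegenerate elliptic equilibrium with Diophantine frequencies, the complement of the KAM tori has exponentially small measure. For the frequencies of the pendulum of Ref.~\cite{CLM}, this estimate has the form $\exp(-cE^{-1/4})$. At high energy gravity is a perturbation of relative size $1/E$, and classical KAM theory leaves out a fraction of order $E^{-1/2}$ even away from the separatrices \cite{BCkam}. Both estimates discard the resonant islands. Biasco and Chierchia \cite{BC2,BCsing}, following a conjecture in Ref.~\cite{AKN}, counted the tori in the islands of mechanical systems with a small generic potential. Their hypotheses involve infinitely many Fourier coefficients, and we know no way to verify such conditions for the double pendulum. Doubly exponential estimates are known for stability times \cite{MG,BFN}, but these do not bound the measure of chaotic motion.

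In this paper we prove that, for equal masses and lengths, the fraction $F(E)$ of the energy surface not covered by invariant tori satisfies
\begin{equation}
F(E)\le \exp\!\Big[-\exp\!\Big(\frac{c}{\sqrt E}\log\frac1E\Big)\Big]\quad (E\to0),
\qquad
F(E)\le E^{-1+o(1)}\quad (E\to\infty).
\label{eq:main}
\end{equation}
We also treat general masses and lengths. The main step is a lower bound for the twist inside an island, valid for a resonant potential of arbitrary shape. Section~\ref{sec:pendulum} describes the two integrable limits and defines the fractions. Section~\ref{sec:fraction} develops the method and proves the bounds, stated there as Theorems~\ref{thm:low} and~\ref{thm:high}. Section~\ref{sec:conclusion} discusses what remains open.

\section{The double pendulum}
\label{sec:pendulum}

\subsection{Dynamics at low energy}
\label{ssec:lowlimit}

Let $m_1,m_2$ be the masses, $l_1,l_2$ the lengths, and $\varphi,\psi$ the angles of the inner and outer arms with the downward vertical. The Lagrangian is
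\begin{equation}
\mathcal L=\tfrac12A_1\dot\varphi^2+B\cos(\psi-\varphi)\,\dot\varphi\dot\psi+\tfrac12A_2\dot\psi^2-g_1(1-\cos\varphi)-g_2(1-\cos\psi),
\end{equation}
where $A_1=(m_1+m_2)l_1^2$, $A_2=m_2l_2^2$, $B=m_2l_1l_2$, $g_1=(m_1+m_2)gl_1$ and $g_2=m_2gl_2$. The units are fixed, and the rest position has $E=0$.

Since $B\neq0$, the normal frequencies $\omega_1<\omega_2$ are distinct. Put $\alpha=\omega_2/\omega_1$. The Hamiltonian is even, so for $\alpha\ne3$ its Birkhoff normal form is
\begin{equation}
H=\omega_1I_1+\omega_2I_2+\bar H_4(I_1,I_2)+O_6 .
\label{eq:birkhoff}
\end{equation}
Here $I_1,I_2$ are the actions of the modes, $\bar H_4$ is the average of the quartic terms over their phases, and $O_6$ is of order six in the Cartesian coordinates. The twist along the energy surface is measured by
\begin{equation}
\tau=\bar H_4(1/\omega_1,-1/\omega_2).
\end{equation}

For equal masses and lengths we may take $m_j=l_j=g=1$. The modes are given by $\varphi=x_1+x_2$ and $\psi=\sqrt2(x_1-x_2)$, with $\omega_{1,2}^2=2\mp\sqrt2$. The quartic part of $H$ is minus that of $\mathcal L$, namely
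\[
\tfrac{1}{\sqrt2}\big[(\sqrt2-1)x_1-(\sqrt2+1)x_2\big]^2(\dot x_1^2-\dot x_2^2)-\tfrac1{24}(2\varphi^4+\psi^4).
\]
Put $s_j=\langle x_j^2\rangle=\omega_jI_j/4$. Then $\langle x_j^4\rangle=\frac32s_j^2$, $\langle\dot x_j^2\rangle=\omega_j^2s_j$ and $\langle x_j^2\dot x_j^2\rangle=\frac12\omega_j^2s_j^2$. Hence
\[
\bar H_4=\Big(\tfrac{5\sqrt2}{2}-\tfrac{31}8\Big)s_1^2+\tfrac12s_1s_2-\Big(\tfrac{5\sqrt2}{2}+\tfrac{31}8\Big)s_2^2,
\]
and therefore
\begin{equation}
\alpha=1+\sqrt2,\qquad \tau=-\tfrac{33}{64}.
\label{eq:equal}
\end{equation}

In general, $\tau$ and $\alpha$ are analytic functions of the masses and lengths. By Eq.~\eqref{eq:equal}, $\tau\neq0$ almost everywhere. The function $\alpha$ is not constant, since it tends to $1$ when $l_1=l_2$ and $m_2\to0$.

\subsection{Dynamics at high energy}
\label{ssec:highlimit}

Put $\vartheta=\psi-\varphi$ and
\[
M=A_1+A_2+2B\cos\vartheta,\qquad M_\pm=A_1+A_2\pm2B,\qquad \Delta=A_1A_2-B^2\cos^2\vartheta .
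\]
All three are positive. In the coordinates
\[
\chi=\varphi+\int_0^\vartheta\frac{A_2+B\cos\vartheta}{M}\,d\vartheta,\qquad s=\int_0^\vartheta\frac{\sqrt\Delta}{M}\,d\vartheta,
\]
the kinetic energy is $\frac12M(\dot\chi^2+\dot s^2)$. Let $\lambda=1/[2(E-g_1-g_2)]$, and let $L,p_s$ be the momenta conjugate to $\chi,s$, multiplied by $\sqrt\lambda$. Up to a bounded change of time, the motion at energy $E$ is the Hamiltonian motion on the level
\begin{equation}
\tfrac12L^2+k+\lambda U=0,\qquad k=\tfrac12p_s^2-\tfrac12M,\qquad U=-M(g_1\cos\varphi+g_2\cos\psi).
\label{eq:level}
\end{equation}
As a function of $\chi$, $U$ contains only the harmonics $\ee^{\pm i\chi}$.

The Hamiltonian $k(s,p_s)$ has a nondegenerate minimum $-M_+/2$ and a nondegenerate saddle at the level $-M_-/2$. Its separatrices bound one region of librations and two of rotations. In each region let $J(k)$ be the action and $T(k)=2\pi J'(k)$ the period. For $\lambda=0$, taking the angle conjugate to $J$ as time gives the reduced Hamiltonian
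\begin{equation}
h(L)=-J(-L^2/2),\qquad 2\pi h'(L)=L\,T(-L^2/2)=\oint\frac{L\sqrt\Delta\;|d\vartheta|}{M\sqrt{M-L^2}} .
\label{eq:hL}
\end{equation}

\begin{lemma}\label{lem:hightwist}
For all masses and lengths, $h''(L)\neq0$ when $L^2<M_-$ and when $M_-<L^2\le M_+$.
\end{lemma}

\begin{proof}
For rotations the range of integration is fixed, and the integrand in Eq.~\eqref{eq:hL} has a positive derivative in $L$. For librations we may take $L>0$. Substitute $\zeta=1/M$ and use $(2B\sin\vartheta)^2=(M_+-M)(M-M_-)$. This gives
\[
2\pi h'(L)=\frac4{\sqrt{M_+}}\int_0^1\frac{\Gamma\big(M_+^{-1}+u(L^{-2}-M_+^{-1})\big)}{\sqrt{u(1-u)}}\,du,\qquad \Gamma(\zeta)=\sqrt{\frac{\Delta}{M-M_-}} .
\]
Moreover,
\[
\frac{d\,\Gamma^2}{d\cos\vartheta}=-\frac{A_1A_2-B^2+B^2(1+\cos\vartheta)^2}{2B(1+\cos\vartheta)^2}<0 .
\]
Thus $\Gamma'(\zeta)>0$, and $h''<0$.
\end{proof}

\subsection{Lyapunov exponents and Poincaré sections}
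\label{ssec:definitions}

We call a point \emph{regular} if it lies on an analytically immersed invariant two-torus on which the flow is linear, up to a change of time. All other points are \emph{irregular}. At a regular point the two Lyapunov exponents tangent to the torus vanish. The torus is Lagrangian, so its normal bundle is dual to its tangent bundle, and the other two exponents vanish as well.

Let $F(E)$ be the normalized Liouville measure of the irregular points of energy $E$. It is an upper bound for the fraction with a positive maximum Lyapunov exponent. Ref.~\cite{CLM} samples instead the section $\psi=0$, $l_2\dot\psi+l_1\dot\varphi\cos\varphi>0$, uniformly in $(\varphi,\dot\varphi)$. Let $F_S(E)$ be the fraction of irregular points for that measure.

Throughout, measure means outer measure. The letters $c,C$ denote positive constants that may change from line to line. An analytic function is holomorphic on the indicated complex domain and real at real points.

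\begin{lemma}\label{lem:section}
For all sufficiently small and all sufficiently large $E$, we have $F_S(E)\le CF(E)^{1/3}$.
\end{lemma}

\begin{proof}
At low energy divide angles and velocities by $\sqrt E$. At high energy divide the velocities by $\sqrt E$ and rescale time accordingly. The energy surface and the flow then have smooth compact limits, in which $0$ is a regular value of $\dot\psi$ on $\{\psi=0\}$. So the part of the section with $|\dot\psi|<\zeta$ has measure at most $C\zeta$. A trajectory starting in the remaining part does not return within a time $c\zeta$. In that time a subset of measure $m$ sweeps a volume at least $c\zeta^2m$. The irregular set is invariant, so $F_S\le C(\zeta+F/\zeta^2)$. Optimizing in $\zeta$ proves the lemma.
\end{proof}

\section{Bounds on the fraction of chaotic trajectories}
\label{sec:fraction}

\subsection{Procedure}
\label{ssec:procedure}

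We cover most of the energy surface by regions in which one angle can serve as time. In each region we proceed as follows.
\begin{enumerate}
\item We pass to a frame rotating with a rational frequency and average over time. This leaves an autonomous system with one degree of freedom and a very small remainder.
\item We average again near the resonance. The weaker the resonant potential is, the smaller the new remainder.
\item We show that the period of the autonomous motion varies with its energy, outside a small set of energies.
\item We check that this twist dominates the remainder and apply the KAM theorem.
\end{enumerate}
The averaging is Neishtadt's \cite{Neishtadt}, and its combination with rational approximation is Lochak's \cite{Lochak}. Steps 1, 3 and 4 follow the plan of Refs.~\cite{BC2,BCsing}. Step 2 and our proof of step 3 replace their genericity assumptions.

We begin with two standard tools, in the form we need. Write $\mathcal B(\sigma,\rho)=\{|\im x|<\sigma,\ |y|<\rho\}$. Hamiltonians are $2\pi$-periodic in $x$ and in $t$. The constants in Lemmas~\ref{lem:avg}--\ref{lem:twist} are absolute.

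\begin{lemma}\label{lem:avg}
Let $K(x,y)+R(x,y,t)$ be analytic on $\mathcal B(\sigma,\rho)$ for $|\im t|<s\le1$. Suppose that $|K|\le a\sigma\rho$ and $|R|\le\mu\le a^2\sigma\rho$, with $a$ sufficiently small. Then a time-periodic canonical transformation brings the Hamiltonian to the form $\tilde K(x,y)+\tilde R(x,y,t)$ on $\mathcal B(\sigma/2,\rho/2)$, $|\im t|<s$, with
\[
|\tilde K-K|\le2\mu,\qquad |\tilde R|\le\mu\,\ee^{-c/a}.
\]
It changes $x/\sigma$ and $y/\rho$ by at most $C\mu/(a\sigma\rho)$. It commutes with every translation of $(x,t)$ that preserves $K$ and $R$, and such a translation preserves $\tilde K$ and $\tilde R$.
\end{lemma}

\begin{proof}
Rescale to $\sigma=\rho=1$; the period in $x$ plays no role. We make $n=\lfloor c_1/a\rfloor$ steps, on domains of size $3/4-j/(4n)$. Suppose we have reached $K_j+R_j$ with $|K_j-K|\le2\mu(1-2^{-j})$ and $|R_j|\le\mu_j=2^{-j}\mu$. Let $\bar R_j$ be the time average of $R_j$, and let $S$ be the primitive in $t$ of $\bar R_j-R_j$ with zero average. Then $|S|\le C\mu_j$.

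For $0\le u\le1$, the flow $\Phi^u$ of $S$ at frozen $t$ moves points by at most $Cn\mu_j\le Cc_1^2/n$. The new Hamiltonian is
\[
(K_j+R_j)\circ\Phi^1+\int_0^1\partial_tS\circ\Phi^u\,du=(K_j+\bar R_j)+R_{j+1}.
\]
By Cauchy's estimates, $|\nabla K|\le Ca$, while $K_j-K$, $R_j$ and $\partial_tS$ have gradients at most $Cn\mu$. Hence $|R_{j+1}|\le C(a+n\mu)n\mu_j\le\mu_j/2$ if $c_1$ is small. Each step commutes with the translations in the statement.
\end{proof}

For a Hamiltonian $h(y)+f(x,y,t)$ and a reduced fraction $p/q$, the \emph{frame $p/q$} is the covering $x=\xi+pt'$, $t=qt'$. In this frame the Hamiltonian is
\begin{equation}
qh(y)-py+qf(\xi+pt',y,qt').
\label{eq:frame}
\end{equation}
It is invariant under $(\xi,t')\mapsto(\xi-2\pi p/q,\,t'+2\pi/q)$. After Lemma~\ref{lem:avg} is applied to it, the autonomous part therefore has period $2\pi/q$ in $\xi$, and the transformation descends to the variables $(x,y,t)$.

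For small $b>0$, call a point with $|y|\le1$ \emph{$b$-good} for $K(x,y)$ if its orbit on the cylinder is closed and the following conditions hold:
\begin{itemize}
\item $K$ is analytic, with $|K|\le1/b$, on the complex $b$-neighborhood of the orbit;
\item $|\nabla K|\ge b$ on the orbit;
\item the period $T(e)$, as a function of the value $e$ of $K$, satisfies $T\le1/b$ and $|T'|\ge b$ at this orbit.
\end{itemize}

\begin{lemma}\label{lem:kam}
There is a constant $C_*$ with the following property. Let $R$ be analytic, with $|R|\le\mu\le b^{C_*}$, on the $b$-neighborhoods of a family of $b$-good orbits, for $|\im t|<b$. Then the points $(x,y,t)$ over these orbits that are irregular for $K+R$ have measure at most $\mu^{1/3}$.
\end{lemma}

\begin{proof}
We use the following case of Theorem 1 of Ref.~\cite{BCkam}. Let $h_0(I)+f(I,\phi)$ be analytic on the complex $r$-neighborhood of a bounded set $D\subset\mathbb R^2$, for $|\im\phi|<s\le1$. Put
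\[
M_0=\sup\|\partial^2h_0\|,\qquad m=M_0^{-2}\inf_D|\det\partial^2h_0|,\qquad \hat\eps=\frac{\sup|f|}{M_0r^2}.
\]
If $m>0$ and $\hat\eps\le cm^8s^{12}$, then analytic invariant tori with linear flow cover $D\times\mathbb T^2$ up to measure $C\max(r,\operatorname{diam}D)^2m^{-7}s^{-9}\sqrt{\hat\eps}$.

Take a good orbit, of energy $e_0$. Near each of its points, the energy $e$ and the time elapsed from the normal line are analytic canonical coordinates on a complex ball of radius $b^C$. In particular $T\ge b^C$. A chain of at most $b^{-C}$ such charts covers the orbit. Consecutive time coordinates differ by a bounded analytic function of $e$ alone, so the accumulated differences vary by at most $b^{-C}|e-e_0|$.

It follows that the action-angle variables $(I,\phi)$ are analytic for $|I-I_0|,|\im\phi|<b^C$, with a larger $C$. Their real domain contains the $b^{C'}$-neighborhood of the orbit, for a constant $C'$. There $K=h(I)$, the first two derivatives of $h$ are at most $b^{-C}$, and $|h''(I_0)|=4\pi^2|T'|/T^3\ge b^4$.

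Let $P$ be conjugate to $t$. Apply the quoted theorem to $\exp(P+h(I)-h(I_0)+R)$ on a box $|P|,|I-I_0|<b^C$. The Hessian determinant of its integrable part is comparable to $h''$. Its tori project to tori of $K+R$ when $P$ is dropped. By Fubini's theorem, the irregular set near our orbit has measure at most $b^{-C}\sqrt\mu$. At most $b^{-C}$ such neighborhoods cover all the good orbits.
\end{proof}

\subsection{Twist inside a resonance}
\label{ssec:twist}

We know nothing about the shape of the resonant potentials. They may have many wells and degenerate critical points, and their size $\delta$ may be anomalously small. We only know that they are analytic in a wide strip. The next lemma shows that this is enough.

\begin{lemma}\label{lem:twist}
Let $\Lambda$ be large, $\eta=\exp(-\Lambda)$, $\beta=\eta^2$ and $16\log\Lambda\le W\le\Lambda$. Let $V(X)$ be $2\pi$-periodic and analytic, with $|V|\le1$ for $|\im X|<W$. Suppose that on the real axis $\min V=0$ and $\max V=\delta\ge\eta$. Let $G(X,v)$ be $2\pi$-periodic in $X$, positive at real points, and analytic with $1\le|G|\le2$ for $|\im X|<W$, $|v|<16\delta$. For $0<e<\delta$ and a well $J(e)$, that is, a component of $\{V<e\}$ on the real circle, put
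\begin{equation}
T(e)=\int_{J(e)}\frac{G(X,e-V(X))}{\sqrt{e-V(X)}}\,dX,\qquad n=1+\frac{\log(1/\delta)}W .
\label{eq:period}
\end{equation}
Then there is a set $\mathcal E\subset\mathbb R$ of measure at most $\eta$ such that, for $e\notin\mathcal E$:
\begin{itemize}
\item[(a)] $|V'(X)|>\beta$ at every real $X$ with $|V(X)-e|\le\beta^2$;
\item[(b)] if $0<e<\delta$, every well has $T(e)\le C/\beta$ and $|T'(e)|\ge\exp(-\Lambda^{Cn})$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find an energy at which $T'$ is large, and then carry this information to other energies by analytic continuation. Note that $|V'|,|V''|\le1$ for $|\im X|\le W-2$.

\emph{Step 1: $V$ is a proper map with few critical points.} Let $\Omega$ be the component of $\{|V|<8\delta\}$, in the cylinder $\mathbb C/2\pi\mathbb Z$, that contains the real circle. We claim that $|\im X|<W/2$ on $\Omega$.

Suppose not. By symmetry, $\Omega$ then meets every circle $1\le|z|\le R$, where $z=\exp(-iX)$ and $R=\exp(W/2)$. The function $u=\log^+(|V|/8\delta)$, extended by zero to $|z|<1$, is subharmonic and at most $\Lambda$. It vanishes somewhere on each circle of radius less than $R$. Under these conditions the Milloux--Schmidt inequality \cite{HKN} states that
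\[
u(z)\le\frac{4\Lambda}\pi\arctan\sqrt{|z|/R}.
\]
Thus $u\le1$ for $|z|\le\exp(W/4)$, and $|V|\le24\delta$ for $|\im X|\le W/4$. The nonconstant Fourier coefficients of $V$ then have total modulus $o(\delta)$, which contradicts the definition of $\delta$. The claim follows, and $V:\Omega\to\{|e|<8\delta\}$ is proper.

At some real point $|V'|\ge\delta/\pi$. By Jensen's formula, $V'$ has at most $C\log(\pi/\delta)$ zeros in the disc of radius $3W/4$ about that point. Each zero in $\Omega$ has at least $cW$ translates in this disc. So $\Omega$ contains $N\le Cn\le C\Lambda$ critical points. Let $\Sigma$ be the set of their values. It contains $0$ and $\delta$.

\emph{Step 2: estimates near the real axis.} Let $\mathcal E_0$ be the closed $\beta^2$-neighborhood, in $\mathbb R$, of
\[
\Sigma\cup\{V(X):X\text{ real},\ |V'(X)|\le\beta\}.
\]
An interval of length $\beta$ that meets $\{|V'|\le\beta\}$ has an image of length at most $2\beta^2$. Hence $\mathcal E_0$ has measure at most $C\beta$. Statement (a) holds outside it.

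Fix $e_0\in(0,\delta)\setminus\mathcal E_0$ and a well $J(e_0)$. Put $\gamma=\beta^3$. Follow the well as $e$ increases, until the first value $e_1$ at which $|V'|=\gamma$ at one of its ends. Then $e_0+\beta^2\le e_1<\delta$. By (a), a point of the well with $V\ge e_0-\beta^2$ is joined to an end by an interval on which $|V'|\ge\gamma$. So for $e_0\le e\le e_1$ and $X\in J(e)$,
\begin{equation}
e-V(X)\ge\min\{\beta^2,\ \gamma\operatorname{dist}(X,\partial J(e))\}.
\label{eq:depth}
\end{equation}
For $e=e_0$ we may replace $\gamma$ by $\beta$, which gives $T(e_0)\le C/\beta$.

Let $\mathcal S(e)$ be the complex $\gamma^3$-neighborhood of $J(e)$. Use Taylor's formula within distance $\gamma$ of the ends, and Eq.~\eqref{eq:depth} elsewhere. They show that the ends are the only roots of $V=e$ in $\mathcal S(e)$, and that $|V-e|\ge\gamma^4/2$ on its boundary. The period is half the integral of the form in Eq.~\eqref{eq:period} over this boundary. Therefore $T$ extends analytically to the $\gamma^5$-neighborhood of $[e_0,e_1]$, where $|T|\le C\gamma^{-2}$.

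\emph{Step 3: $T'$ is large somewhere.} The Abel transform $\Phi(v)=\int_{e_0}^vT(e)(v-e)^{-1/2}de$ satisfies
\begin{equation}
\Phi'(e_1)=\frac{T(e_0)}{\sqrt{e_1-e_0}}+\int_{e_0}^{e_1}\frac{T'(e)}{\sqrt{e_1-e}}\,de .
\label{eq:abel}
\end{equation}
Exchanging the order of integration, we also have
\[
\Phi(v)=\int_{J(v)}\int_{s_0}^1\frac{G(X,s(v-V))}{\sqrt{s(1-s)}}\,ds\,dX,\qquad s_0=\frac{(e_0-V)_+}{v-V}.
\]
As $v$ increases, $s_0$ does not increase. The $v$-derivative of the numerator is $O(1/\delta)$, and the inner integral is at least $\pi$ at the moving ends of $J(v)$. Hence $\Phi'(e_1)\ge\pi/\gamma-C/\delta$. The first term in Eq.~\eqref{eq:abel} is at most $C\beta^{-2}$, which is much smaller. So $T'(e_*)\ge1$ for some $e_*\in[e_0,e_1]$.

Choose $t\in(0,\gamma^{20})$ such that the line $\im e=t$ is at distance at least $\gamma^{21}$ from $\Sigma$. By Step 2 and Cauchy's estimate, $|T'(e_*+it)|\ge1/2$.

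\emph{Step 4: growth under continuation.} Let $\mathcal D=\{|e|<8\delta\}\setminus\Sigma$. Let $e(\zeta)$, $|\zeta|<1$, be its universal covering, with $e(0)=e_0$. Put $k_\zeta=(1+|\zeta|)/(1-|\zeta|)$.

By Step 1, the roots of $V=e(\zeta)$ in $\Omega$ depend holomorphically on $\zeta$, never collide, and never leave $\Omega$. Keeping the complement of $\Omega$ in the $z$-sphere fixed, we obtain a holomorphic motion. By S{\l}odkowski's theorem \cite{Slodkowski}, it extends to a holomorphic motion of the whole sphere, whose map at $\zeta$ is $k_\zeta$-quasiconformal.

By (a), $J(e_0)$ has length at most $2\pi-\beta$. So the ring $\mathcal S(e_0)\setminus\overline{J(e_0)}$ embeds in $\Omega$, and its modulus is at least $c\gamma^3$. Its image at $\zeta$ has modulus at least $c\gamma^3/k_\zeta$, avoids the roots, and carries a single-valued branch of $\sqrt{e-V}$. Integration around this image continues $T$ analytically to the whole $\zeta$-disc.

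On any ring, the squared period of a holomorphic form, times the modulus, is at most the squared $L^2$ norm of the form. This is the Cauchy--Schwarz inequality on a straight cylinder. Thus
\[
|T|^2\le Ck_\zeta\gamma^{-3}\int_\Omega\frac{d^2X}{|e-V(X)|}.
\]
Let $d=\operatorname{dist}(e,\partial\mathcal D)$. Average this inequality over the disc of radius $d/2$ about $e$, on whose lift $k_\zeta$ changes by a bounded factor. Since $\Omega$ has area at most $2\pi W$, we get $|T|^2\le Ck_\zeta\gamma^{-3}W/d$.

For each $w\in\partial\mathcal D$, the function $\log(16\delta/|e(\zeta)-w|)$ is positive and harmonic, and at most $C\Lambda$ at $\zeta=0$. Harnack's inequality gives $\log(1/d)\le Ck_\zeta\Lambda$. With Cauchy's estimate for $T'=dT/de$, we conclude that
\begin{equation}
\log|T'|\le \frac{C\Lambda}{1-|\zeta|}.
\label{eq:growth}
\end{equation}

\emph{Step 5: the hyperbolic distance from $e_0$ to $e_*+it$.} The segment from $e_0$ to $e_0+it$ has hyperbolic length at most $1$ in $\mathcal D$. We show that the horizontal segment from there to $e_*+it$ has length at most $Cn\log\Lambda$.

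For $e$ on this segment let $w$ be a nearest point of $\Sigma$, so that $d=|e-w|\le0.6\,\delta$. Choose $w'\in\Sigma\setminus\{w\}$ minimizing $m=\big|\log(|w'-w|/d)\big|$. The ring centered at $w$ with radii $d\exp(\pm m)$ avoids $\Sigma$. One of the points $0,\delta$ is at a distance between $\delta/2$ and $2\delta$ from $w$, so the outer radius is at most $2\delta$ and the ring lies in $\mathcal D$. As in Ref.~\cite{BP}, comparison with this ring and with the disc of radius $d$ about $e$ bounds the hyperbolic density at $e$ by $C/[d(1+m)]$.

Take a minimal spanning tree of $\Sigma$. Its path from $w$ to $w'$ has fewer than $N$ edges, none longer than $|w-w'|$. Let $(w_1,w_2)$ be the first edge whose length $\ell$ is at least $\min(d,|w-w'|)/2N$. Then $|w_1-w|\le d/2$, and $\big|\log(|e-w_1|/\ell)\big|\le m+\log3N$. The density at $e$ is therefore at most
\[
\frac{C}{|e-w_1|\,\big[1+\big(\big|\log(|e-w_1|/\ell)\big|-\log3N\big)_+\big]} .
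\]
For a fixed edge, integrate this expression over the whole segment, splitting it into dyadic ranges of $|e-w_1|$. At most $C\Lambda$ ranges occur, so the integral is at most $C(\log N+\log\Lambda)$. There are fewer than $2N$ oriented edges, which proves the bound.

\emph{Step 6: conclusion.} The path of Step 5 stays in the neighborhood of Step 2. Its lift therefore ends at a point $\zeta_*$ with $|T'|\ge1/2$ and $1-|\zeta_*|\ge\Lambda^{-Cn}$. Apply the three circles theorem with radii $\beta^3$, $|\zeta_*|$ and $(1+|\zeta_*|)/2$, using Eq.~\eqref{eq:growth}. It gives $|T'|\ge\exp(-\Lambda^{Cn})$ at some point with $|\zeta|\le\beta^3$; this is immediate if $|\zeta_*|\le\beta^3$. By Schwarz's lemma, that point has $|e-e_0|\le\beta^2/40$. Also $|T'|\le\exp(C\Lambda)$ for $|e-e_0|\le\beta^2/2$.

We now use Cartan's estimate \cite{Levin}. Suppose a holomorphic function is bounded by $M_1$ on a disc of radius $20R$ and reaches modulus $m_1$ on the concentric disc of radius $R$. Then on the smaller disc its modulus is at least $m_1(m_1/M_1)^{C\log(1/\beta)}$, outside discs whose radii sum to at most $\beta R$. Thus $|T'|\ge\exp(-\Lambda^{Cn})$, with a larger $C$, on the interval $|e-e_0|\le\beta^2/40$ except for a set of measure $\beta^3$.

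At most $C\beta^{-2}$ such intervals cover $(0,\delta)\setminus\mathcal E_0$. They contain no critical values, and each carries at most $N$ wells. Adding the exceptional sets to $\mathcal E_0$ gives a set $\mathcal E$ of measure at most $C\Lambda\beta\le\eta$.
\end{proof}

\subsection{Criterion for regularity}
\label{ssec:criterion}

We now combine the three lemmas. A resonance of denominator $q$ multiplies the width of the strip by $q$, which explains the form of the last hypothesis below.

\begin{proposition}\label{prop:criterion}
For every $\theta\in(0,1/20]$ there is $\kappa>0$ such that the following holds for all sufficiently small $\eps$. Let $h(y)+f(x,y,t)$ be analytic on $\mathcal B(\sigma,r)$ for $|\im t|<\eps^\kappa$, with
\[
\sigma\ge1,\qquad \eps^{1/2-\theta}\le r\le1,\qquad |f|\le\eps,\qquad |h'|,\ |h''|,\ |h''|^{-1}\le\eps^{-\kappa}.
\]
Suppose that every fraction $p/q$ in $h'((-r,r))$ satisfies $q\sigma\ge\theta\log(1/\eps)$. Then the irregular points with $|y|<r/2$ have measure at most $\exp(-\eps^{-\kappa})$.
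\end{proposition}

\begin{proof}
We take $\kappa$ much smaller than $\theta$ and set
\[
\rho=\eps^{(1-\theta)/2},\qquad Q=\eps^{-1/100},\qquad \Lambda=\eps^{-2\kappa},\qquad \eta=\exp(-\Lambda),\qquad W=\tfrac{\theta}{100}\log(1/\eps).
\]
Move the origin to any real $y_0$ with $|y_0|\le r/2$, and multiply both $y$ and the Hamiltonian by $h''(y_0)$. On $|y|<\rho$ we then have $h''=1+o(1)$ and $|f|\le\eps^{1-\kappa}=o(\rho^2)$. It suffices to bound the irregular set in $|y|<\rho/100$ by $C\sqrt\eta$, since the covering and the rescaling cost a factor at most $\eps^{-2}$.

\emph{First averaging.} Dirichlet's theorem gives a reduced fraction $p/q$ with $q\le Q$ and $|qh'(0)-p|\le1/Q$. Up to a constant, $|qh-py|\le2\rho/Q$. Apply Lemma~\ref{lem:avg} to Eq.~\eqref{eq:frame} on $\mathcal B(\sigma/2,\rho)$, for $|\im t'|<\eps^{1/10}$, with $a=4/Q$. We obtain $qK+R$, where $|R|\le\mu_1=\exp(-cQ)$. On $\mathcal B(\sigma/4,\rho/3)$, up to a constant,
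\[
K=h(y)-\frac pqy+O(\eps^{1-\kappa}),\qquad K_{yy}=1+o(1).
\]
The number $\mu_1$ is smaller than any fixed power of $\eta$, and $\eta$ is smaller than any fixed power of $\eps$. Factors of $q$ will not affect the estimates of goodness below.

If an orbit of $K$ is a graph over $\xi$ on which $K_y\neq0$, then
\begin{equation}
T=\int_0^{2\pi}\frac{d\xi}{|K_y|},\qquad |T'|=\int_0^{2\pi}\frac{K_{yy}}{|K_y|^3}\,d\xi\ge1 .
\label{eq:rotation}
\end{equation}
Suppose that $|h'(0)-p/q|\ge\rho/20$. Then all orbits through $|y|\le\rho/50$ are of this kind, with $|K_y|\ge c\rho$. They are $\eps$-good, and Lemma~\ref{lem:kam} finishes this case.

Otherwise $p/q$ is a value of $h'$, so $q\sigma\ge100W$. Put $X=q\xi$. Shift $y$ by the solution $y_c(\xi)$ of $K_y=0$, which satisfies $|y_c|\le\rho/19$, and subtract a constant from $K$. On $\mathcal B(\sigma/4,\rho/4)$ we now have
\[
K=V(X)+\big(\tfrac12+o(1)\big)y^2,\qquad |V|\le C\eps^{1-\kappa}.
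\]
On the real axis, $\min V=0$ and $\max V=\delta\le\eps^{1/2}$. The points of interest have $|y|\le\rho/10$.

By Eq.~\eqref{eq:rotation}, those with $K\ge2\max(\delta,\eta)$ are $\eta$-good, and Lemma~\ref{lem:kam} applies to them. If $\delta\le2\eta$, the others have measure at most $C\sqrt\eta$. It remains to treat the region $K<2\delta$ when $\delta>2\eta$.

\emph{Second averaging.} Put $\rho_2=\min(\rho/4,\delta^{1/4})$, so that $\delta=o(\rho_2^2)$. By the three lines theorem, $|V|\le\sqrt\delta$ for $|\im\xi|\le\sigma/8$. Hence $|K|\le2\rho_2^2$ on $\mathcal B(\sigma/8,\rho_2)$. Since $q\le\delta^{-1/50}$, Lemma~\ref{lem:avg} applies there with $a=\delta^{1/5}$. It changes $K$ by at most $2\mu_1$, moves $y$ by less than any fixed power of $\eta$, and reduces the remainder to
\begin{equation}
\mu_2=\mu_1\exp(-c\,\delta^{-1/5}).
\label{eq:mu2}
\end{equation}
We keep the letters $K,V,\delta$ for the new autonomous part, its critical value in $y$, and the oscillation of that value, again normalized by $\min V=0$. The number $\delta$ has changed by a factor $1+o(1)$, and it suffices to treat $K\le3\delta$.

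Write $K=V(X)+u^2/2$ with $y=Y(X,u)$. Here $Y$ is analytic and $Y_u=1+o(1)$ for $|u|<\rho_2/4$ and $|\im X|<2W$. Up to a power of $q$, the period of a libration is given by Eq.~\eqref{eq:period} with
\[
G(X,v)=\frac{Y_u(X,\sqrt{2v})+Y_u(X,-\sqrt{2v})}{\sqrt2}=\sqrt2+o(1).
\]
This function is analytic for $|v|<16\delta$, so Lemma~\ref{lem:twist} applies. The points with $K\in\mathcal E$ have measure at most
\[
C\int_0^{2\pi}\!\!\int_{\mathcal E\cap\{e>V\}}\frac{de\,dX}{\sqrt{e-V}}\le C\sqrt\eta .
\]

All other points with $K\le3\delta$ are $b$-good, with $b=\exp(-\Lambda^{Cn})$. Indeed, $|K_y|\ge\beta^2/2$ where $|u|\ge\beta^2$, and (a) gives $|K_X|\ge\beta/2$ elsewhere. The conditions on the period follow from (b) for librations. For rotations they follow from Eq.~\eqref{eq:rotation}, since (a) forces $e>\delta+\beta^2$.

Finally, if $\kappa/\theta$ is small enough,
\[
\log(1/b)=\Lambda^{Cn}=\eps^{-2C\kappa}\,\delta^{-200C\kappa/\theta}\le\delta^{-1/10}.
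\]
By Eq.~\eqref{eq:mu2}, $\mu_2\le b^{C_*}$. Lemma~\ref{lem:kam} bounds the remaining irregular set by $\mu_2^{1/3}\le\eta$.
\end{proof}

\subsection{Chaotic fraction at low energy}
\label{ssec:low}

From now on, constants may depend on the masses, the lengths and $g$. Among the continued fraction convergents $p/q$ of $\alpha$, take the last one with $q\le E^{-1/2}$, and call its denominator $q(E)$. It satisfies $|q\alpha-p|\le\sqrt E$.

\begin{theorem}\label{thm:low}
Suppose that $\tau\neq0$ and that $\alpha$ is not a fraction with denominator at most $4$. Then there is $c>0$ such that, for all sufficiently small $E>0$,
\begin{equation}
F(E),\ F_S(E)\le\exp\big(-E^{-c\,q(E)}\big).
\label{eq:low}
\end{equation}
For equal masses and lengths, both fractions are at most $\exp[-\exp(cE^{-1/2}\log(1/E))]$. For almost all masses and lengths, they are at most $\exp[-\exp(E^{-1/2+o(1)})]$.
\end{theorem}

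\begin{proof}
In the coordinates of Eq.~\eqref{eq:birkhoff}, the energy surface is covered by the two solid tori $\omega_jI_j\le2E/3$. We treat $j=2$. The case $j=1$ is the same, with $\alpha$ and $p/q$ replaced by $1/\alpha$ and $q/p$.

\emph{Reduction.} Take the phase $t$ of the first mode as time. Describe the second mode by $z=\sqrt I\,\ee^{ix}$ and $w=\sqrt I\,\ee^{-ix}$, where $I=I_2$. Consider the dilates
\[
\mathcal U_s=\{(z,w)\in\mathbb C^2:\ |z|,|w|<sE^{7/15},\ \ \omega_2|zw|<s^2E\}
\]
of one complex domain. On $\mathcal U_{0.95}$, for $|\im t|<1$, the equation $H=E$ has an analytic solution $I_1$ of modulus comparable to $E$, because the term $O_6$ is $O(E^{14/5})$ there. The reduced Hamiltonian is $-I_1=h(zw)+P(z,w,t)$, where
\begin{equation}
h'=\alpha+O(E),\qquad h''=\frac{2\omega_2^2\tau}{\omega_1}+O(E),\qquad |P|\le CE^{14/5}.
\label{eq:reduced}
\end{equation}

\emph{Normalization at the central periodic orbit.} We arrange that $P$ vanishes to fifth order at $z=w=0$. Divide $z,w$ by $\sqrt E$ and the Hamiltonian by $E$, and drop the constant term of $h$. On a fixed bidisc, $h$ is then $O(E)$-close to $\alpha zw$, and $P=O(E^2)$.

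We seek a polynomial $S$ of degree four in $(z,w)$, with periodic coefficients, whose time-one map turns the $4$-jet of the Hamiltonian into a time-independent polynomial in $zw$. We require $S$ to contain no time-independent terms $(zw)^j$. The linearization of this equation at the Hamiltonian $\alpha zw$ multiplies $z^jw^k\ee^{ilt}$ by $i(l+(j-k)\alpha)$. Since $\alpha,2\alpha,3\alpha,4\alpha$ are not integers, it is invertible in the supremum norms on the $t$-strip, with $\partial_tS$ included in the norm of $S$. The implicit function theorem gives a solution, and $S=O(E^2)$ because $S=0$ when $P=0$.

On the rescaled $\mathcal U_{0.95}$ we have $|z|,|w|\le E^{-1/30}$. There $S$, its first derivatives, and the change that its flow makes in $zw$ are all $O(E^{2-4/30})$. Undo the scaling and absorb the new $4$-jet in $h$. Equation~\eqref{eq:reduced} then still holds on $\mathcal U_{0.9}$, and $P$ vanishes to fifth order. Our solid torus lies in $\omega_2I\le0.7E$.

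\emph{Shells.} Fix $0<I_0\le0.7E/\omega_2$, and put $y=I-I_0$ and $\sigma=\frac1{40}\log(1/I_0)$. The set $\mathcal B(\sigma,I_0/10)$ lies in $\mathcal U_s$ for some $s\le\min\{0.9,\,C(I_0/E)^{7/15}\}$. Schwarz's lemma on complex lines through the origin gives, on this set,
\[
|P|\le CE^{14/5}(I_0/E)^{7/3}=CE^{7/15}I_0^{7/3}=:\mu .
\]

Pass to the frame $p/q$, with $q=q(E)$ and $|\im t'|<c/q$. We have $|qh'-p|\le C\sqrt E$ and $q\mu=o(EI_0/\sigma)$. So Lemma~\ref{lem:avg} applies on $\mathcal B(\sigma/2,I_0/10)$ with $a=C\sqrt E/\sigma$. It moves $y$ by $o(I_0)$ and leaves a remainder at most $q\mu\,\ee^{-cq\sigma}$. The autonomous correction is at most $2q\mu$ and has period $2\pi/q$. On $|\im\xi|<\sigma/8$ it therefore differs from its mean by at most $Cq\mu\,\ee^{-q\sigma/8}$.

Back in the variables $(x,y,t)$, we obtain a Hamiltonian $\tilde h(y)+\tilde f$ on $\mathcal B(\sigma/10,I_0/40)$, for $|\im t|<c$, with
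\[
\tilde h'=\alpha+O(E),\qquad c\le|\tilde h''|\le C,\qquad |\tilde f|\le\eps:=I_0^{7/3}\ee^{-cq\sigma}.
\]

We check the hypotheses of Proposition~\ref{prop:criterion}. For $\theta\le1/20$ we have $I_0/40\ge\eps^{1/2-\theta}$. A fraction $p'/q'\neq p/q$ in the range of $\tilde h'$ satisfies $1/(qq')\le C\sqrt E/q$, so $q'\ge cq$. Since $\log(1/\eps)\le Cq\sigma$, the condition on denominators holds with a fixed $\theta>0$.

The irregular set in $|I-I_0|<I_0/100$ thus has measure at most $\exp(-\eps^{-\kappa})\le\exp(-I_0^{-cq})$. Sum this over $I_0=0.99^j\cdot0.7E/\omega_2$, $j\ge0$. The Liouville measure is comparable to $dx\,dI\,dt$ and has total mass of order $E$. This gives Eq.~\eqref{eq:low} for $F$, with a smaller $c$, and Lemma~\ref{lem:section} gives it for $F_S$.

For equal masses and lengths, the hypotheses hold by Eq.~\eqref{eq:equal}. All partial quotients of $1+\sqrt2$ equal $2$, so $q(E)\ge E^{-1/2}/3$. For almost every real number $\alpha$, successive denominators satisfy $q_{j+1}=q_j^{1+o(1)}$, so $q(E)=E^{-1/2+o(1)}$. The preimage of a null set under a nonconstant analytic function is null. The last assertion therefore follows from Subsection~\ref{ssec:lowlimit}.
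\end{proof}

The proof of the bound on $F$ uses only Eq.~\eqref{eq:birkhoff}. Under the hypothesis on $\alpha$, that normal form exists without any parity assumption. The bound therefore holds at any nondegenerate minimum of an analytic Hamiltonian with two degrees of freedom that satisfies the same conditions on $\alpha$ and $\tau$.

\subsection{Chaotic fraction at high energy}
\label{ssec:high}

Here the wide strip comes from the fact that $U$ is a trigonometric polynomial in $\chi$.

\begin{theorem}\label{thm:high}
If
\begin{equation}
m_1l_1^2+m_2(l_1+l_2)^2\neq m_1l_1l_2,
\label{eq:nonres}
\end{equation}
and in particular whenever $l_1\ge l_2$, then $F(E)\le E^{-1+o(1)}$ as $E\to\infty$. For the remaining masses and lengths, $F(E)\le E^{-2/3+o(1)}$. In all cases $F_S(E)\to0$.
\end{theorem}

\begin{proof}
Fix a small $\gamma>0$, and put $\ell=\log(1/\lambda)$ and $\sigma=\gamma\ell/8$. We work with Eq.~\eqref{eq:level} and take the angle $t$ conjugate to $J$ as time. For librations put $x=\chi$. For rotations subtract a constant multiple of $t$ from $\chi$, so that $x-\varphi$ is periodic in $t$. This only adds a linear term to $h(L)$. In both cases $|U|\le C\ee^\sigma$ for $|\im x|<\sigma$.

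We also use the classical fact that, near a nondegenerate equilibrium, an analytic Hamiltonian with one degree of freedom is a function of the product of two suitable analytic coordinates \cite{Vey}. These are real canonical coordinates at a saddle, and complex coordinates $z,w$ as above at a minimum.

\emph{Away from the minimum of $k$.} Fix a small $c_1>0$. Let $L_0^2\le M_+-c_1$ and $d=|L_0^2-M_-|\ge\lambda^{1-\gamma}$. Near the saddle, the flow multiplies the two normal coordinates by reciprocal exponentials, with a rate analytic in $k$. The rest of each orbit takes a bounded time. Hence near the separatrices
\[
T(k)=T_1(k)\log|k+M_-/2|+T_2(k),
\]
with $T_1,T_2$ analytic and $T_1\neq0$.

Let $k$ and $t$ be complex, with $|k+L_0^2/2|<d\ell^{-2}$ and $|\im t|<\ell^{-2}$. The passage times and the exponents above then have imaginary parts $O(1/\ell)$. So $(s,p_s)$ is an analytic function of $(k,t)$ that stays close to the real domain. The formula for $T$ and Lemma~\ref{lem:hightwist} give
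\[
|h'|\le C\ell,\qquad c/d\le|h''|\le C/d\qquad\text{for } |L-L_0|<d\ell^{-3}.
\]

Since $\lambda\ee^\sigma=o(d\ell^{-2})$, we can solve Eq.~\eqref{eq:level} for $k$. The reduced Hamiltonian is $-J=h(L)+O(\ell\lambda\ee^\sigma)$. Put $y=(L-L_0)/d$ and divide the Hamiltonian by $d$. Proposition~\ref{prop:criterion} applies with $r=\ell^{-3}$, $\eps=\lambda^{\gamma/2}$ and $\theta=1/20$. Its condition on denominators holds for every $q\ge1$, because $\sigma=\frac14\log(1/\eps)$.

\emph{Near the minimum of $k$.} Here $J=zw$ and $k=-M_+/2+\omega zw+O((zw)^2)$, with $\omega^2=BM_+^2/\Delta(0)$. The momentum $L$ is close to one of the values $L_*=\pm\sqrt{M_+}$, and
\[
\frac{\omega^2}{L_*^2}=\frac{m_1l_1^2+m_2(l_1+l_2)^2}{m_1l_1l_2}.
\]
Let $U_1$ be the Taylor polynomial of $U$ of degree one in $(z,w)$. The equation $\{L_*L+\omega zw,S\}=-U_1$ involves only the divisors $L_*$ and $L_*\pm\omega$. Under Eq.~\eqref{eq:nonres} it has a solution $S(\chi,z,w)$ of the same form as $U_1$.

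The time-one map of $\lambda S$ fixes $\chi$, moves $L,z,w$ by $O(\lambda\ee^\sigma)$, and cancels $\lambda U_1$. For $d\ge\lambda^{1-\gamma}$, on the set $|z|,|w|\le C\sqrt d$, $|L-L_*|\le Cd$, Eq.~\eqref{eq:level} becomes
\[
\tfrac12L^2+k(zw)+O(\lambda d\,\ee^{2\sigma})=0 .
\]
Take $L_0$ with $M_+-L_0^2=d\in[\lambda^{1-\gamma},2c_1]$. Solve for $J$ on $|L-L_0|<r=cd$, $|\im t|<1$. We get $-J=h(L)+f$ with $|f|\le\eps:=\lambda^{\gamma/2}d^2$, and $c\le|h''|\le C$ by Lemma~\ref{lem:hightwist}. Since $\log(1/\eps)\le3\ell$, Proposition~\ref{prop:criterion} applies with $\theta=\gamma/24$.

If Eq.~\eqref{eq:nonres} fails, we replace $U_1$ by the term of degree zero, whose only divisor is $L_*$. The error is then $O(\lambda\sqrt d\,\ee^{2\sigma})$, and the same bound on $f$ holds for $d\ge\lambda^{2/3-\gamma}$.

\emph{Summation.} We need $O(\ell^4)$ intervals of $L$ in all. On each, the Liouville measure is at most $C\ell\,dx\,dL\,dt$. Together they contribute at most $\exp(-\lambda^{-c})$ to $F(E)$, where $c$ depends on $\gamma$.

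The points left out have $k$ within $C\lambda^{1-\gamma}$ of one of its two critical values. If Eq.~\eqref{eq:nonres} fails, the distance at the minimum is $C\lambda^{2/3-\gamma}$ instead. At these points $|L|\ge c$, so the Liouville measure is comparable to $d\chi\,ds\,dp_s$. Their measure is therefore $O(\ell\lambda^{1-\gamma})$ in the first case and $O(\lambda^{2/3-\gamma})$ in the second. Since $\lambda$ is of order $1/E$ and $\gamma$ is arbitrary, the bounds on $F$ follow. Lemma~\ref{lem:section} gives the statement on $F_S$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have proved the two ordered ends of the transition observed in Ref.~\cite{CLM}, with the rates in Eq.~\eqref{eq:main}. At low energy the chaotic fraction is doubly exponentially small, both on the energy surface and on the Poincaré section used in the simulations. It vanishes to infinite order at $E=0$. Hence no nonzero law $a\,\ee^{bE}+a'$ can be its asymptotic form, although such a law may fit well over a finite range. At high energy the fraction tends to zero for all masses and lengths. Apart from an exponentially small set, chaos is then confined to thin layers around the separatrices of the weightless pendulum and around its outstretched rotations.

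Our results are upper bounds. We have not computed the constants or the energies at which the bounds begin to hold, so they cannot be compared point by point with the simulations. We have not proved lower bounds, monotonicity in $E$, or the prevalence of chaos at intermediate energies. Heuristic estimates of the widths of the separatrix layers suggest that both bounds in Eq.~\eqref{eq:main} have the right form, and proving this is a natural next problem.

\end{document}
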